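\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\hr}{\hat\rho}
\newcommand{\fh}{\mathfrak h}
\newcommand{\I}{\mathsf I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
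\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{Derivation of the Chern--Simons--Schr\"odinger equation\\ for the ideal anyon gas in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider point-like anyons with a small statistics parameter $\alpha$, at positive density and possibly in a constant magnetic field. We prove that their time evolution follows the Chern--Simons--Schr\"odinger equation, with an error per unit area that tends to zero with $\alpha$ uniformly in the number of particles. The thermodynamic limit can therefore be taken at fixed $\alpha$. No global condensate is assumed. The result holds as long as the effective solution stays uniformly smooth. This is the case for all times if the data are periodic, for instance for a Laughlin state with an imprinted periodic phase. For arbitrary initial states of bounded energy per unit area, we obtain convergence along subsequences to random weak solutions, for all times.
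\end{abstract}

\section{Introduction}
\subsection{General Introduction}

Anyons are planar particles whose exchange produces a phase $e^{\ii\pi\alpha}$. Since the works \cite{ZHK,JP}, it is customary to describe an anyon gas by a classical wave coupled to a Chern--Simons gauge field. In applications $\alpha$ is a constant of the material, the particle number $N$ is macroscopic, and the total flux $\alpha N$ is very large.

The rigorous theory of this approximation concerns a different regime, $\alpha=\beta/N$ with $\beta$ fixed. For ground states we refer to \cite{LR,ALG}. Girardot and Lee \cite{GL} gave the first derivation of the time-dependent Chern--Simons--Schr\"odinger (CSS) equation. They treated small $\beta$, short times, and fluxes smeared over a radius $R\gtrsim(\log N)^{-1/2+\eps}$. Recently Lee and Triay \cite{LT} reached all $\beta$, all times and $R=e^{-\kappa N}$, where a cubic term with coefficient $4\pi\beta\tanh(\beta\kappa)$ appears. In both works the whole gas carries a bounded number of flux quanta, and almost all particles occupy one orbital.

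At fixed $\alpha$, the thermodynamic limit has been studied for the ground state energy \cite{LS18,AFS}, but we know of no result on effective dynamics. Even for bosons with a regular pair potential, letting the volume diverge before the mean-field limit was singled out as an open problem in \cite{DFPP}. See \cite{PPS,FK,Fer} for progress on globally condensed states.

Here we derive the CSS equation for point-like anyons with no upper bound on $N$ in terms of $\alpha$. In this regime one expects only algebraic order at large distances \cite{GM}. We therefore compare the quantum and the classical system locally, in a gauge attached to the point of observation.

\subsection{The Anyon Gas}

Let $x^\perp=(-x_2,x_1)$ and $K(x)=x^\perp/|x|^2$. Fix $B\in\R$, possibly zero. For $0<\alpha\le1$ put
\begin{equation}\label{eq:H}
D_j=\nabla_j+\ii\alpha\sum_{l\ne j}K(x_j-x_l)-\frac{\ii B}2x_j^\perp,\qquad \langle H\rangle_\Psi=\sum_{j=1}^N\|D_j\Psi\|^2 .
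\end{equation}
The form domain consists of all $\Psi\in L^2(\R^{2N})$ with $D_j\Psi\in L^2$ off the set where two particles coincide. Smooth functions with compact support off that set form a core \cite[Theorem 5]{LS14}. (One truncates $|\Psi|$ and uses logarithmic cutoffs, and neither $B$ nor the symmetry of $\Psi$ plays a role.) The restriction of $H$ to symmetric functions is the Hamiltonian of $N$ ideal anyons. States are symmetric, normalized and of finite energy, and $\Psi_t=e^{-\ii tH}\Psi$.

We normalize the empirical density and the one-body density matrix by the flux:
\[
\hr=\alpha\sum_{j=1}^N\delta_{x_j},\qquad \gamma[\Psi]=\alpha N\Tr_{2,\dots,N}|\Psi\rangle\langle\Psi| .
\]
We use a unit of length in which $\hr$ is of order one. This is no restriction, because a dilation only changes $B$ and the unit of time.

\subsection{The Dynamics}
\subsubsection{The Chern--Simons--Schr\"odinger Equation}

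\begin{definition}[\textbf{CSS equation}]
With $D=\nabla+\ii A$, $D_t=\partial_t+\ii A_0$ and $J=2\im(\bar uDu)$, the CSS equation is the system
\begin{equation}\label{eq:css}
\ii D_tu=-D\cdot Du+4\pi|u|^2u,\qquad \curl A=2\pi|u|^2-B,\qquad \partial_tA-\nabla A_0=-2\pi J^\perp .
\end{equation}
Given $T>0$ and constants $(M_k)_{k\ge0}$, a smooth solution on $[0,T]\times\R^2$ is called \emph{regular} if $|D^ku|\le M_k$ for all $k$.
\end{definition}

Regular solutions need not decay, and they may have vortices or vanish on large sets. With the energy density $e(u)=|Du|^2+2\pi|u|^4$, they satisfy
\begin{equation}\label{eq:cons}
\partial_t|u|^2+\dv J=0,\qquad \partial_te(u)=2\dv\re(\overline{D_tu}\,Du).
\end{equation}
For $u=\sqrt\beta\,\varphi$ and $B=0$, \eqref{eq:css} is the equation of \cite{LT} with $\kappa=\infty$. For $B>0$ it is the system of Zhang, Hansson and Kivelson \cite{ZHK}, with a contact coupling that is fixed by the statistics.

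\subsubsection{The Centred Gauge}

Identify $\R^2$ with $\mathbb C$ and let $\langle x\rangle=(1+|x|^2)^{1/2}$. Fix a smooth symmetric real function $\vartheta$ such that
\[
\vartheta(x,y)=\operatorname{Arg}(1-x/y)\qquad\text{for }|y|\ge3\langle x\rangle .
\]
To construct it, cut off this expression to $|y|\ge2\langle x\rangle$ and add the same function with $x,y$ exchanged. Fix also a smooth field $K_\infty$ equal to $K$ outside the unit disc, and set
\[
\cK(x,y)=K(x-y)-\nabla_x\vartheta(x,y),\qquad \cL(x,y)=\cK(y,x)-K_\infty(y).
\]
\emph{Both kernels vanish for $|y|\ge3\langle x\rangle$.} Hence the potentials
\begin{equation}\label{eq:gauge}
A[\nu](x)=\int\cK(x,y)\,d\nu(y)-\frac B2x^\perp,\qquad A_0[J](x)=\int\cL(x,y)\cdot J(y)\,dy
\end{equation}
make sense without any decay of $\nu$ and $J$. If $\partial_t\nu+\dv J=0$, they satisfy $\curl A=2\pi\nu-B$ and $\partial_tA-\nabla A_0=-2\pi J^\perp$. This follows from $\curl K=2\pi\delta$ and the symmetry of $\vartheta$.

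Every regular solution can thus be brought to the \emph{centred gauge} $A=A[|u|^2]$, $A_0=A_0[J]$, uniquely up to a constant phase. Let $\cU$ be the set of regular solutions in this gauge. It is compact for locally uniform convergence of all derivatives, since the bounds $M_k$ control the derivatives of $|u|^2$ and $J$, and then locally those of $A$, $A_0$ and $u$. For $q\in\R^2$, let $u^q\in\cU$ be the translate $u(t,\cdot+q)$ in the centred gauge, with the gauge function normalized to vanish at $(t,x)=(0,0)$.

The many-body counterpart is
\[
\Psi^q(x_1,\dots,x_N)=\exp\Big(\ii\alpha\sum_{j<l}\vartheta(x_j,x_l)-\frac{\ii B}2\sum_jq^\perp\cdot x_j\Big)\Psi(x_1+q,\dots,x_N+q).
\]
This unitary map turns $D_j$ into $\nabla_j+\ii A[\hr-\alpha\delta_{x_j}](x_j)$. It removes the Aharonov--Bohm phases that distant particles imprint near $q$.

\begin{definition}[\textbf{Weak solutions}]
A weak solution is a weakly continuous map $\psi:[0,T]\to L^2_\loc(\R^2)$ with the following properties, the potentials being given by \eqref{eq:gauge}. For almost every $t$ we have $\psi_t\in H^1_\loc$, and $e(\psi)\in L^1_\loc([0,T]\times\R^2)$. For $f,h\in C_c^\infty(\R^2)$, the quantities $c=\langle f,\psi\rangle$ and $\rho(h)=\int h|\psi|^2$ equal, for almost every $t$, their initial values plus the time integrals of
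\begin{equation}\label{eq:X}
\cX c=-\ii\langle Df,D\psi\rangle-\ii\langle f,(A_0+4\pi|\psi|^2)\psi\rangle,\qquad \cX\rho(h)=\int\nabla h\cdot J .
\end{equation}
\end{definition}

By the inequalities of H\"older and Young, both expressions in \eqref{eq:X} are bounded by $C(1+\int_\Omega e(\psi))$ for some disc $\Omega$. For instance, locally $\|A_0\psi\|_1\le C\|J\|_{4/3}\|\psi\|_4\le C\|D\psi\|_2\|\psi\|_4^2$.

\subsection{Main Theorem}

Let $g(x)=e^{-\langle x\rangle}$ and $\fh=L^2(g\,dx)$. We measure the error near the origin, and the error per unit area in a set $\Lambda$, by
\begin{align*}
\mathsf d(\Psi,u)&=\Tr\big|\sqrt g\,(\gamma[\Psi]-|u\rangle\langle u|)\sqrt g\,\big|+\big\langle\,\big|\hr(g)-\|u\|_\fh^2\big|\,\big\rangle_\Psi,\\
\Delta_\Lambda(\Psi,u)&=\frac1{|\Lambda|}\int_\Lambda\mathsf d(\Psi^q,u^q)\,dq .
\end{align*}

\begin{theorem}[\textbf{CSS dynamics, uniformly in the particle number}]\label{thm:main}
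Fix $B$, $T$ and $(M_k)$. For every $\eps>0$ there is $\delta>0$ with the following property. Let $0<\alpha\le\delta$, let $\Lambda$ be a disc of radius at least $1/\delta$, and let $u$ be a regular solution of \eqref{eq:css}. Let $\Psi$ be a state of any number $N$ of anyons such that
\begin{equation}\label{eq:hyp}
\Delta_\Lambda(\Psi,u_0)\le\delta,\qquad \alpha\langle H\rangle_\Psi\le\int_\Lambda e(u_0)+\delta|\Lambda| .
\end{equation}
Then
\[
\sup_{0\le t\le T}\Delta_\Lambda(\Psi_t,u_t)\le\eps .
\]
\end{theorem}

The number $\delta$ depends neither on $N$ nor on $\Lambda$. States satisfying \eqref{eq:hyp} exist for every regular solution, once $\alpha$ is small and $\Lambda$ is large (Proposition~\ref{prop:states}). Every smooth periodic datum, with any number of vortices per cell, gives a solution that is regular for every $T$ (Proposition~\ref{prop:periodic}).

For $B>0$ an explicit ground state of $H$ is the Laughlin function
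\[
\Psi^{\mathrm L}=c\prod_{j<l}|x_j-x_l|^\alpha\,e^{-B\sum_j|x_j|^2/4}.
\]

\begin{corollary}[\textbf{Dynamics of the Laughlin liquid}]\label{cor:laughlin}
Let $B>0$, and let $S$ be a smooth real function whose gradient is periodic under a lattice. Let $\Psi=e^{\ii\sum_jS(x_j)}\Psi^{\mathrm L}$, and let $\Lambda$ be the disc of area $2\pi\alpha N/B$ centred at the origin. Let $u$ be the global solution of \eqref{eq:css} given by Proposition~\ref{prop:periodic} for the datum $u_0=\sqrt{B/2\pi}\,e^{\ii S}$, $A=0$. Then for every $T>0$
\[
\lim_{\alpha\to0}\ \limsup_{N\to\infty}\ \sup_{0\le t\le T}\Delta_\Lambda(\Psi_t,u_t)=0 .
\]
\end{corollary}

The CSS equation also emerges when nothing is known about the initial state except the size of its energy.

\begin{theorem}[\textbf{Arbitrary initial states}]\label{thm:weak}
Let $\alpha_n\to0$, let $\Lambda_n$ be sets of finite positive area, and let $\Psi_n$ be states with any particle numbers and with $\alpha_n\langle H\rangle_{\Psi_n}\le C|\Lambda_n|$. For every $T$ there are a subsequence and a random weak solution $\psi$ such that, for all $t\in[0,T]$,
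\[
\frac1{|\Lambda_n|}\int_{\Lambda_n}\sqrt g\,\gamma[\Psi_{n,t}^q]\sqrt g\,dq\longrightarrow\E\,|\sqrt g\,\psi_t\rangle\langle\sqrt g\,\psi_t|
\]
in trace norm. The empirical density seen from a uniformly distributed point $q\in\Lambda_n$ converges in law to $|\psi_t|^2$.
\end{theorem}

\begin{remark}
The distance $\mathsf d$ resolves the density and the phase on the length scale of one flux quantum. In particular it sees individual vortices.
\end{remark}

\begin{remark}
The proof uses compactness and gives no rate in $\alpha$. For non-periodic data, the regularity of $u$ on $[0,T]$ is an assumption, as in most hydrodynamic limits. The Cauchy theory of \cite{BBS,Lim} concerns finite mass.
\end{remark}

\subsection{Strategy of the Proof}
\subsubsection{Structure of the Paper}

We follow the approach to mean-field limits through Wigner measures, a Liouville equation and the superposition principle, due to Ammari and Nier \cite{AN08,AN15}; see also \cite{AL}. Three further ingredients are needed.

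The first is the centred gauge, in which the evolution of a local observable only involves nearby particles. The local exclusion principle of Lundholm and Seiringer \cite{LS18} then gives compactness from the energy per unit area alone (Section~\ref{sec:bounds}).

The second is a class of observables adapted to point fluxes. Ordinary one-body operators do not preserve the form domain. We dress them with the factor $|x|^\alpha$, familiar from trial states \cite{LS18,ALG}, and write the energy in Bogomolny form. Their time derivative then contains only a single covariant derivative of $\Psi$ (Section~\ref{sec:evol}).

The third is a weak--strong uniqueness theorem for solutions of infinite mass (Section~\ref{sec:css}). It is a relative energy argument in the spirit of \cite{Daf}, in which the energy inequality is known only in expectation. We conclude in Section~\ref{sec:con} and construct the initial states in Appendix~\ref{app:states}.

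\subsubsection{Notations and Basic Identities}

The letters $\Omega,\Omega'$ denote discs. Scalar products are antilinear on the left. We write $\langle\cdot,\cdot\rangle$ for that of $L^2$ and $(\cdot,\cdot)$ for that of $\fh^{\otimes k}$. Constants $C$ may depend on discs and test functions, but never on $\alpha$ or $N$.

For a vector $V$ let $V_+=V_1+\ii V_2$. Bogomolny's identity reads
\begin{equation}\label{eq:bog}
|D\psi|^2+\curl A\,|\psi|^2=|D_+\psi|^2+\tfrac12\curl J .
\end{equation}
Off the coincidence set, each particle feels the field $-B$. Hence, on the core and then on the whole form domain,
\begin{equation}\label{eq:bogN}
|D_j\Psi|^2=|D_{j,+}\Psi|^2+B|\Psi|^2+\curl_j\im(\bar\Psi D_j\Psi).
\end{equation}
For a classical field with $\curl A=2\pi|\psi|^2-B$, the same right side equals $e(\psi)$. This is the origin of the quartic term.

Finally, let $K_\eps(x)=x^\perp/\max(|x|,\eps)^2$ for $0<\eps\le1$. We define $\cK_\eps$, $\cL_\eps$ and $A_\eps$ by putting $K_\eps$ in place of the singular term $K(x-y)$.

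\section{Useful Properties}\label{sec:bounds}

In Sections \ref{sec:bounds}--\ref{sec:evol} all objects are in the centred gauge. An \emph{ensemble} is a random pair $(\Psi,U)$, where $\Psi$ is a state with deterministic $\alpha$ and $N$, and $U\in\cU$ is a label. Brackets $\langle\cdot\rangle$ include the average $\E$ over the ensemble. The energy measure is
\[
\mathsf e(h)=\alpha N\,\E\int h(x_1)|D_1\Psi|^2 .
\]
A sequence of ensembles is \emph{admissible} if $\alpha\to0$ and $\mathsf e$ is bounded on unit discs, uniformly in their centre and along the sequence.

Given $k\ge0$, write $Y=(x_{k+1},\dots,x_N)$, $\hr_Y=\alpha\sum_{l>k}\delta_{x_l}$ and
\[
\I_k[\Xi]=\alpha^k\frac{N!}{(N-k)!}\,\E\int\Xi\,dY\qquad(\I_k=0\text{ if }k>N).
\]
Inside $\I_k$, norms and scalar products refer to the first $k$ variables. If $m\le k$ and $\Xi\ge0$ is a symmetric function of $x_{m+1},\dots,x_N$, symmetrization gives
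\begin{equation}\label{eq:rule}
\I_k\Big[1_{\hr_Y(g)\le M}\int\Xi\prod_{i=m+1}^kg(x_i)\,dx_i\Big]\le(M+k\alpha)^{k-m}\,\I_m[\Xi].
\end{equation}
So, once the density is cut off, each additional localized particle only costs a constant.

\subsection{A Priori Bounds}

\begin{lemma}[\textbf{Local exclusion}]\label{lem:apriori}
Along an admissible sequence, $\langle\hr(\Omega)^2\rangle\le C$ uniformly over unit discs. Moreover
\begin{equation}\label{eq:apriori}
\langle\hr(g)^2\rangle\le C,\qquad \I_1\big[\|\Psi\|^2_{L^6(\Omega)}\big]\le C,
\end{equation}
and every radial nonincreasing $\tau\ge0$ supported in $\{|x|\le2\}$ satisfies
\begin{equation}\label{eq:pair}
\alpha^2\sum_{j\ne l}\langle1_\Omega(x_j)\,\tau(x_j-x_l)\rangle\le C\|\tau\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Theorem 2.1 and Section 4.1]{LS18}, the Neumann ground state energy of $n\ge2$ ideal anyons in a square $Q$, with $B=0$, is at least $c\alpha n^2/|Q|$, where $c>0$ is universal. The particles outside $Q$ can be gauged away. If $Q$ has side at most $4$, the external potential is bounded on $Q$ after a change of gauge. With $n_Q$ the number of particles in $Q$, we obtain
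\[
\alpha^2\langle n_Q(n_Q-1)\rangle\le C|Q|\big(\mathsf e(Q)+\langle\hr(Q)\rangle\big).
\]
For unit squares this gives $\langle\hr(Q)^2\rangle\le C$, and hence the bound on $\hr(g)$. The $L^6$ bound follows from the diamagnetic and Sobolev inequalities in $x_1$.

Two points at distance at most $s\le2$ lie in a common square of one of four shifted grids of mesh $2s$. Summing over the squares that meet $\Omega$ proves \eqref{eq:pair} for $\tau=1_{|x|\le s}$. The general case follows by superposition.
\end{proof}

\subsection{Local Limit Measures}

We identify a positive measure $\nu$ satisfying $\nu(g)<\infty$ with the finite measure $g\nu$ on the sphere $\R^2\cup\{\infty\}$. Let $\cY$ be the product of $\cU$ with the finite positive measures on the sphere, in the weak topology. This space is locally compact, and $\nu(g)$ is bounded on its compact subsets.

We say that an admissible sequence \emph{converges} to a probability measure $\mu$ on $\cU\times\fh$ if $\mu$ is invariant under $\psi\mapsto e^{\ii s}\psi$ and
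\begin{equation}\label{eq:conv}
\I_k\big[(W(U,\hr_Y)\Psi,\Psi)\big]\longrightarrow\int\big(W(U,|\psi|^2)\psi^{\otimes k},\psi^{\otimes k}\big)\,d\mu
\end{equation}
for all $k\ge0$ and all norm-continuous, compactly supported maps $W$ from $\cY$ to the bounded operators on $\fh^{\otimes k}$. By \eqref{eq:apriori}, the convergence then extends to bounded continuous $W$ if $k=1$, and to continuous $W$ with $|W|\le C(1+\nu(g))$ if $k=0$.

We use the following form of the quantum de Finetti theorem (\cite[Section 6]{AN08}, \cite[Theorem 4.2]{LNR}). Consider states on a bosonic Fock space for which all moments of $\alpha$ times the particle number stay bounded as $\alpha\to0$. Along a subsequence, $\alpha^kk!$ times their $k$-body density matrices converge weakly-$*$, for all $k$, to $\int|\psi^{\otimes k}\rangle\langle\psi^{\otimes k}|\,d\mu$ for a phase-invariant probability measure $\mu$.

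\begin{lemma}[\textbf{Compactness}]\label{lem:compact}
Every admissible sequence has a convergent subsequence.
\end{lemma}

\begin{proof}
For $0\le F\in C_c(\cY)$, consider the operator $\gamma_F^{(k)}=\I_k[F(U,\hr_Y)\,|\Psi)(\Psi|\,]$ on $\fh^{\otimes k}$. Let $\nu(g)\le M$ on the support of $F$. There the potential felt by $x_1$ is bounded in $L^{3/2}(\Omega)$. So, in the variable $x_1$,
\begin{equation}\label{eq:reg}
\|\Psi\|_{H^{1/3}(\Omega)}\le C\|\Psi\|_{W^{1,6/5}(\Omega)}\le C\big(\|D_1\Psi\|_{L^2(\Omega)}+\|\Psi\|_{L^6(\Omega)}\big).
\end{equation}
By \eqref{eq:rule} and Lemma~\ref{lem:apriori}, $\gamma_F^{(k)}$ has bounded local $H^{1/3}$ energy in each variable, and uniformly small mass outside a large disc. It is therefore relatively compact in the trace class. Its trace is at most $\|F\|_\infty(M+k\alpha)^k$. By a diagonal argument we may assume that $\gamma_F^{(k)}$ converges in trace norm for all $F$ and $k$.

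Apply to each particle of $F(U,\hr)^{1/2}\Psi$ the isometry $f\mapsto(\sqrt gf,\sqrt{1-g}f)$ and trace out the second Fock space. Identifying $\fh$ with $L^2$ through $\sqrt g$, we get a non-normalized state whose rescaled density matrices are $\gamma_F^{(k)}+o(1)$, because $\sqrt F$ is uniformly continuous. Hence
\[
\lim\gamma_F^{(k)}=\int|\psi^{\otimes k})(\psi^{\otimes k}|\,d\mu_F
\]
for a finite phase-invariant measure $\mu_F$ on $\fh$. The trace bound shows that $\mu_F$ is carried by $\|\psi\|_\fh^2\le M$, so it is determined by these moments. Thus $F\mapsto\mu_F$ is positive and linear, and it defines a measure $\mu$ on $\cY\times\fh$. Its mass is one by \eqref{eq:apriori}.

Let $h=g$ or $h\in C_c(\R^2)$, and expand
\[
\int F\,\Big(\nu(h)-\int h|\psi|^2\Big)^2d\mu .
\]
Each of the three products is the limit of $\langle F\hr(h)^2\rangle$, since removing one or two particles changes $\hr(h)$ by $O(\alpha)$. So the integral vanishes, and $\nu=|\psi|^2$ almost surely. This proves \eqref{eq:conv} when $W$ is $F$ times a constant operator. A partition of unity gives the general case.
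\end{proof}

\begin{lemma}[\textbf{Convergence of gradients}]\label{lem:grad}
Let an admissible sequence converge to $\mu$. Then $\psi\in H^1_\loc$ for $\mu$-almost every $\psi$, and for $W$ as in \eqref{eq:conv} and $k\ge1$,
\begin{equation}\label{eq:gradconv}
\I_k\big[(W\Psi,D_1\Psi)\big]\longrightarrow\int\big(W\psi^{\otimes k},D\psi\otimes\psi^{\otimes(k-1)}\big)\,d\mu .
\end{equation}
For every $0\le\zeta\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:lsc}
\iint\zeta|D_+\psi|^2d\mu\le\liminf\I_1\Big[\int\zeta|D_{1,+}\Psi|^2\Big],\qquad \iint\zeta\,e(\psi)\,d\mu\le\liminf\mathsf e(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:reg} and lower semicontinuity, $\int F\|\psi\|_{L^3(\Omega)}^2d\mu<\infty$ for $0\le F\in C_c(\cY)$. So $D\psi=\nabla\psi+\ii A[|\psi|^2]\psi$ is a well-defined distribution. We have $\|A[\nu]-A_\eps[\nu]\|_{L^{3/2}(\Omega)}\le C\eps^{1/3}\nu(g)$. Hence, for $f\in C_c^\infty(\Omega)$ and on the support of $F$, integration by parts in $x_1$ gives
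\begin{equation}\label{eq:ibp}
\langle f,D_1\Psi\rangle=-\big\langle(\nabla+\ii A_\eps[\hr_Y])f,\Psi\big\rangle+O\big((\eps^{1/3}+\alpha/\eps)\|\Psi\|_{L^3(\Omega)}\big).
\end{equation}
The same holds for $\psi$, without the term $\alpha/\eps$. The map $\nu\mapsto A_\eps[\nu]\in C(\overline\Omega)$ is continuous. Using \eqref{eq:conv} and then letting $\eps\to0$, we find
\[
\I_1\big[F|\langle f,D_1\Psi\rangle|^2\big]\to\int F|\langle f,D\psi\rangle|^2d\mu ,
\]
for each component of $D$ and for $D_+$.

Take $f=\zeta p_i$, where the $p_i$ form an orthonormal basis of polynomials in $L^2(\zeta dx)$. Sum over finitely many $i$, apply Bessel's inequality on the left, and then let the number of terms grow and $F\uparrow1$. This gives the first bound in \eqref{eq:lsc} and its analogue for $D$. So $D\psi\in L^2_\loc$. The diamagnetic inequality gives $\psi\in L^p_\loc$ for all $p<\infty$. Then $A\in L^\infty_\loc$ and $\psi\in H^1_\loc$.

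For \eqref{eq:gradconv} we may take $W=FW_0$ with $W_0$ constant. By Cauchy--Schwarz and \eqref{eq:rule}, the left side is bounded by $C(\Tr W_0\gamma_F^{(k)}W_0^*)^{1/2}$. The right side obeys the corresponding bound. Since $\gamma_F^{(k)}$ converges in trace norm, it suffices to treat $W_0$ of rank one, with range spanned by $(f/g)\otimes f'$, where $f\in C_c^\infty$ and $f'\in\fh^{\otimes(k-1)}$. This case follows from \eqref{eq:ibp} and \eqref{eq:conv}.

Finally, integrate \eqref{eq:bogN} against $\zeta(x_1)$. The density and current terms converge by \eqref{eq:conv} and \eqref{eq:gradconv}; the cutoff is removed using $\langle\hr(\Omega)1_{\hr(g)>M}\rangle\le C/M$. The first bound in \eqref{eq:lsc} and \eqref{eq:bog} now give the second.
\end{proof}

\section{Chern--Simons--Schr\"odinger Equation}\label{sec:css}

\subsection{Periodic Solutions}

A \emph{periodic datum} is the lift to $\R^2$ of a smooth section $u_0$ of a Hermitian line bundle over a flat torus, together with a smooth connection $A^{\mathrm{in}}$ such that $\curl A^{\mathrm{in}}=2\pi|u_0|^2-B$.

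\begin{proposition}[\textbf{Global regularity}]\label{prop:periodic}
For every periodic datum, \eqref{eq:css} has a global smooth periodic solution. For every $T$ it is regular on $[0,T]$, with suitable constants $M_k$.
\end{proposition}

\begin{proof}
On the torus write $A=A^{\mathrm{in}}+a$, with
\[
a=2\pi\nabla^\perp\Delta^{-1}(|u|^2-|u_0|^2)+h(t),\qquad \dot h=-2\pi\operatorname{mean}(J^\perp),\qquad A_0=2\pi\Delta^{-1}\dv J^\perp .
\]
Here $h(0)=0$, and $\Delta^{-1}$ acts on the part of zero mean. The continuity equation shows that these potentials solve the two field equations.

Let $s\ge3$. On bounded sets of $(u,h)\in H^s\times\R^2$, the real coefficients $a$ and $A_0+4\pi|u|^2$ are bounded in $H^s$, and $\dv a=0$. These coefficients in $L^2$, and also $\dot h$, are Lipschitz functions of $(u,h)\in L^2\times\R^2$; for $J$ one integrates by parts. Solving the linear Schr\"odinger equation with the coefficients of the previous iterate thus gives, for short times, a sequence that is bounded in $H^s$ and contracts in $L^2$. Its limit is a solution, which continues as long as its $H^s$ norm is bounded.

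Mass and energy are conserved by \eqref{eq:cons}. Put $n_k=\sum_{l\le k}\|D^lu\|_2$. Commuting derivatives through \eqref{eq:css} shows that $(\ii D_t+D\cdot D)D^ku$ is a linear combination of components of $BD^ku$ and of $D^{k_1}u\,\overline{D^{k_2}u}\,D^{k_3}u$ with $k_1+k_2+k_3=k$. The inequality
\[
\|D^lu\|_{2k/l}\le C\|u\|_\infty^{1-l/k}\|D^ku\|_2^{l/k}
\]
is proved by integration by parts, with a constant independent of the connection \cite[Section 12]{Ham}. It gives $\dot n_k\le C_k(1+\|u\|_\infty^2)n_k$.

By the diamagnetic inequality, $|u|$ is bounded in $H^1$, and its $W^{1,4}$ norm is at most $Cn_2$. The Brezis--Wainger inequality \cite{BW} yields $\|u\|_\infty^2\le C\log(2+n_2)$. So $n_2$, and then every $n_k$, is bounded on bounded time intervals. These quantities control the $H^s$ norms and $\sup|D^ku|$.
\end{proof}

\subsection{Weak--Strong Uniqueness}

Let $\zeta_L(x)=e^{-\langle x\rangle/L}$.

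\begin{proposition}[\textbf{Uniqueness at infinite mass}]\label{prop:unique}
Let $(\psi,u)$ be a random pair, where $\psi$ is a weak solution, $u\in\cU$ and $\psi_0=u_0$. Suppose that for every integer $L\ge2$ and almost every $t$
\begin{equation}\label{eq:enineq}
\E\int\zeta_L\,e(\psi_t)\le\E\int\zeta_L\,e(u_t).
\end{equation}
Then $\psi=u$ almost surely.
\end{proposition}

\begin{proof}
Steps 1--3 concern a fixed realization with $\int_0^T\!\int\zeta_Le(\psi)<\infty$ for all $L$. The symbols $A,A_0,D,D_t,J$ and $\rho=|u|^2$ refer to $u$. Constants depend only on $T$ and the $M_k$.

\medskip\noindent\emph{Step 1: a relative gauge.} Let $r=|\psi|^2-\rho$, and let $j$ be the current of $\psi$ minus $J$. Then $\partial_tr+\dv j=0$ and $r(0)=0$. Fix a radial $0\le\sigma\in C_c^\infty$ of integral one. By Newton's theorem, $K_s=K-K*\sigma$ is integrable with compact support. The kernel $\cL(x,y)+K_s(x-y)$ is smooth, so
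\[
\eta(t,x)=\int_0^t\!\!\int\big(\cL(x,y)+K_s(x-y)\big)\cdot j(t',y)\,dy\,dt'
\]
is smooth in $x$ and absolutely continuous in $t$. Replace $\psi$ by $e^{\ii\eta}\psi$. Its potentials become $A+a$ and $A_0+a_0$, where
\begin{equation}\label{eq:a}
a_0=-K_s*j,\qquad a=K_s*r+b,\qquad b=-2\pi\int_0^t\sigma*j^\perp\,dt' .
\end{equation}
The first formula holds by construction. In the second, both sides vanish initially and solve $\partial_ta-\nabla a_0=-2\pi j^\perp$.

\medskip\noindent\emph{Step 2: three identities.} Put $w=\psi-u$ and $\xi=(D+\ii a)\psi-Du=Dw+\ii a\psi$. Then
\begin{gather}
r=2\re(\bar uw)+|w|^2,\qquad j=2\im(\bar wDu+\bar u\xi+\bar w\xi),\label{eq:rj}\\
\ii D_tw=-D\cdot\xi-\ii a\cdot(Du+\xi)+(a_0+4\pi r)\psi+4\pi\rho w .\label{eq:w}
\end{gather}
Write $|w|^2=r-2\re(\bar uw)$. Using the continuity equation for $r$, and \eqref{eq:w} multiplied by the smooth function $\bar u$, we get
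\begin{equation}\label{eq:id1}
\partial_t|w|^2=-2\dv\im(\bar w\xi)+2a\cdot\re(\bar u\xi-\bar wDu)+2(a_0+4\pi r)\im(\bar wu).
\end{equation}

Next let $v=\ii D_tu$, $E=-2\pi J^\perp$ and $P=\ii D_tDu=Dv-Eu$. These functions are bounded, and
\begin{gather*}
\ii D_tv=-D\cdot P+E\cdot Du+4\pi\rho v+4\pi\ii\dot\rho u,\\
\dot\rho=2\im(\bar uv),\qquad \partial_tJ=2\re(\bar vDu-\bar uP).
\end{gather*}
The part of the energy that is linear in the perturbation is $\lambda=2\re(\bar vw)+a\cdot J$. Indeed
\begin{equation}\label{eq:id2}
\begin{split}
e(\psi)-e(u)&=|\xi|^2+2\pi r^2+\ell,\\
\ell:=2\re(\overline{Du}\cdot\xi)+4\pi\rho r&=\lambda+2\dv\re(\overline{Du}\,w)+2a\cdot\im(\bar wDu)+4\pi\rho|w|^2 .
\end{split}
\end{equation}
From \eqref{eq:w} and the equation for $v$,
\begin{align*}
2\partial_t\re(\bar vw)={}&-2\dv\im(\bar v\xi+\bar wP)+E\cdot j-a\cdot\partial_tJ-a_0\dot\rho+\mathcal R,\\
\mathcal R:={}&-2E\cdot\im(\bar w\xi)-2a\cdot\re(\bar v\xi-\bar wP)+2(a_0+4\pi r)\im(\bar vw)-4\pi\dot\rho|w|^2 .
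\end{align*}
The field equation for $a$ gives $\partial_t(a\cdot J)=a\cdot\partial_tJ+\dv(a_0J)+a_0\dot\rho-E\cdot j$. Adding the two identities,
\begin{equation}\label{eq:id3}
\partial_t\lambda=\dv\big(a_0J-2\im(\bar v\xi+\bar wP)\big)+\mathcal R .
\end{equation}
These identities hold in distributions, with zero initial values for $|w|^2$ and $\lambda$. The solution $\psi$ has only been tested against smooth functions.

\medskip\noindent\emph{Step 3: the relative energy.} The field $b$ need not be square integrable, so we cut off the region where it may be large. Let
\[
\kappa=\int_0^tg*|j|\,dt',\qquad \theta=\Theta(\kappa),
\]
where $\Theta$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $|\nabla g|\le g$ and $\sigma\le Cg$,
\begin{equation}\label{eq:kappa}
|\nabla\kappa|\le\kappa,\qquad |b|\le C\kappa,\qquad g*|r|\le g*r+2g*\rho\le\kappa+C .
\end{equation}
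Write $[f]=\int\zeta_Lf$ and define
\[
\cN=[\theta|w|^2+\min(\kappa,2)^2],\qquad \cF=[|\xi|^2+2\pi r^2]+\cN,\qquad \cB=L^{-1}[|w|+|\xi|+|a_0|].
\]

Say that $f$ is \emph{of class $p$} if $[|f|^p]\le C\cF$. Convolution with $K_s$ or $g$ preserves each class, uniformly in $L\ge2$. A product of functions of conjugate classes is of class $1$. We have $|w|^2\le r^2+C$ and $|w|^4\le C(r^2+|w|^2)$. Together with \eqref{eq:a}, \eqref{eq:rj} and \eqref{eq:kappa}, this shows the following.
\begin{itemize}
\item The functions $w$, $1_{\kappa\ge1}$ and $\min(\kappa,2)$ are of class $2$ and of class $4$.
\item The functions $\xi$, $r$ and $1_{\kappa\le2}\,a$ are of class $2$.
\item Each of $|j|$, $|a_0|$ and $\dot\kappa$ is bounded by a sum $f_2+f_{4/3}$, where $f_p$ is of class $p$ and does not depend on $L$.
\end{itemize}

Test \eqref{eq:id1} and \eqref{eq:id3} with $\zeta_L\theta$. By the list above, the terms that are not divergences contribute at most $C\cF$. Since
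\[
|\nabla(\zeta_L\theta)|\le C\zeta_L(L^{-1}+1_{\kappa\ge1}),
\]
the divergences contribute at most $C(\cF+\cB)$. Also $\frac d{dt}[\min(\kappa,2)^2]\le2[\min(\kappa,2)\dot\kappa]\le C\cF$.

It remains to bound $[|\dot\theta|(|w|^2+|\lambda|)]$. The functions $\zeta_L$, $\kappa$ and $\dot\kappa$ vary by at most a factor $3$ over distance one. By \eqref{eq:a} and \eqref{eq:kappa}, the integral of $|w|^2+|\lambda|$ over the unit disc centred at $y$ is bounded whenever $\kappa(y)\le6$. Averaging over unit discs therefore gives
\[
[|\dot\theta|(|w|^2+|\lambda|)]\le C[\dot\kappa\,1_{1/3\le\kappa\le6}]\le C[\dot\kappa\min(\kappa,2)]\le C\cF .
\]
We have shown that, for almost every $t$,
\begin{equation}\label{eq:low}
\cN(t)+|[\theta\lambda](t)|\le C\int_0^t(\cF+\cB).
\end{equation}

Use the first expression for $\ell$ in \eqref{eq:id2} to estimate $[(1-\theta)\ell]$, and the second to estimate $[\theta\ell]$. This gives $|[\ell]-[\theta\lambda]|\le C\sqrt{\cN\cF}+C\cB$. With \eqref{eq:id2} and \eqref{eq:low} we conclude that
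\begin{equation}\label{eq:gron}
\cF(t)\le2[e(\psi_t)-e(u_t)]+C\cB(t)+C\int_0^t(\cF+\cB).
\end{equation}

\medskip\noindent\emph{Step 4: removing the weight.} The expectation $\int_0^T\E\cF$ is finite, since $\cF\le C[1+e(\psi)]$. Take expectations in \eqref{eq:gron}, and use \eqref{eq:enineq} and Gr\"onwall's lemma. We obtain
\begin{equation}\label{eq:twice}
\int_0^T\E\cF\le C\int_0^T\E\cB,
\end{equation}
with $C$ independent of $L$. We use this inequality twice.

Write $|w|+|\xi|+|a_0|\le f_2+f_{4/3}$ as above. In two dimensions $[1]\le CL^2$, so Young's inequality gives $\cB\le\eps\cF+C_\eps$ for every $\eps>0$. Hence \eqref{eq:twice} bounds $\int_0^T\E\cF$ uniformly in $L$. By monotone convergence, $f_p\in L^p(d\mathbb P\,dt\,dx)$ for $p=2$ and $p=4/3$.

As $L\to\infty$, the function $\zeta_L/L$ tends to zero weakly in $L^2$ and strongly in $L^4$. So the right side of \eqref{eq:twice} tends to zero. Since $\cF$ increases with $L$, it vanishes. Thus $\kappa=0$, which gives $j=0$ and $\eta=0$, and $w=0$ for almost every $t$. Weak continuity extends this to all $t$.
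\end{proof}

\section{Evolution of Local Observables}\label{sec:evol}

In this section the ensembles evolve by the Schr\"odinger equation, with labels fixed in time. We assume that they are admissible uniformly in $t\in[0,T]$.

\subsection{Dressed Observables}

Fix $k\ge0$, $f\in C_c^\infty(\Omega)$ and a real function
\[
F(U,\nu)=F_0(U)F_1(\nu(h_1),\dots,\nu(h_m)).
\]
Here $F_0$ is continuous, $F_1\in C_c^\infty(\R^m)$, $h_1=g$, and the other $h_a$ are real functions in $C_c^\infty(\R^2)$. Let $\nu(g)\le M$ on the support of $F$. Define
\[
\omega(x)=\min(|x|/\alpha,1)^\alpha,\qquad \omega_X=\prod_{i\le k}\prod_{l>i}\omega(x_i-x_l),\qquad \varphi=\omega_X\,f(x_1)\cdots f(x_k).
\]
With scalar products in the first $k$ variables, put
\[
\Phi(Y)=\langle\varphi,\Psi_t\rangle,\qquad O(t)=\I_k\big[F(U,\hr_Y)|\Phi|^2\big].
\]
The classical counterpart of $O$ is $F|c|^{2k}$ with $c=\langle f,\psi\rangle$. We extend $\cX$ from \eqref{eq:X} to such functions by the chain rule, with $\cX F_0=0$.

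\begin{proposition}[\textbf{Limit of the Heisenberg equation}]\label{prop:heis}
The function $O$ is $C^1$, and $|O'|\le C$. If the ensembles at time $t$ converge to $\mu$, then
\[
O(t)\to\int F|c|^{2k}d\mu,\qquad O'(t)\to\int\cX\big(F|c|^{2k}\big)\,d\mu .
\]
\end{proposition}

\begin{proof}
On the support of $F$ at most $C/\alpha$ particles are near $\Omega$, and $\int(1-\omega)\le\pi\alpha^2$. Hence
\begin{equation}\label{eq:jas}
\int_{\Omega^k}(1-\omega_X)^2\,dx_1\cdots dx_k\le C\alpha
\end{equation}
uniformly in $Y$. The limit of $O(t)$ follows from \eqref{eq:conv}.

\medskip\noindent\emph{Step 1: the exact derivative.} Up to the prefactor in $\I_k$, $O$ is the expectation of the bounded self-adjoint operator $\Psi\mapsto F\varphi\Phi$. Let $K_<(x)=K(x)1_{|x|<\alpha}$, so that $\partial_+\omega=-\ii\alpha(K_<)_+\,\omega$. Define
\begin{gather*}
\tilde\cK(x,y)=\cK(x,y)-K_<(x-y),\\
\tilde\cL(z,x)=\cL(z,x)-K_<(x-z),\qquad \check\cL(z,x)=\cL(z,x)+K_<(x-z).
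\end{gather*}
The first two kernels are locally bounded. For the first particle,
\[
D_{1,+}(F\varphi\Phi)=G_1:=F\Phi\,\omega_X\Big(\partial_{1,+}+\ii\alpha\sum_{l\ne1}\tilde\cK_+(x_1,x_l)-\frac{\ii B}2(x_1^\perp)_+\Big)f^{\otimes k}.
\]

For the particle $x=x_{k+1}$, write $D_x=D^0+\ii\alpha\sum_{i\le k}\cL(x_i,x)$. The operator $D^0$ does not involve $x_1,\dots,x_k$. Differentiating under the integral gives
\[
D^0_+\Phi=\langle\varphi,D_{x,+}\Psi\rangle-\ii\alpha\sum_{i\le k}\langle\varphi,\check\cL_+(x_i,x)\Psi\rangle .
\]
Therefore $D_{x,+}(F\varphi\Phi)=F\varphi\langle\varphi,D_{x,+}\Psi\rangle+\alpha G_2$, where
\[
G_2=\varphi\Big(\Phi\sum_a\partial_aF\,\partial_+h_a(x)+\ii F\Phi\sum_{i\le k}\tilde\cL_+(x_i,x)-\ii F\sum_{i\le k}\langle\varphi,\check\cL_+(x_i,x)\Psi\rangle\Big).
\]

The same computation applies to each component of the full gradient. There the singular kernels are multiplied by $\omega$, and $|x|^{\alpha-1}$ is locally square integrable. So for fixed $\alpha$ and $N$, the map $\Psi\mapsto F\varphi\Phi$ is bounded on the form domain. Hence $O$ is $C^1$, and its derivative is twice the imaginary part of the form of $H$ evaluated on $(F\varphi\Phi,\Psi)$, times the prefactor.

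By \eqref{eq:bogN}, this form is $\sum_l\langle D_{l,+}\cdot,D_{l,+}\cdot\rangle+BN\langle\cdot,\cdot\rangle$. The last term and the terms $F|\langle\varphi,D_{l,+}\Psi\rangle|^2$ are real. By symmetry,
\begin{equation}\label{eq:Oprime}
O'=2k\im\I_k\big[\langle G_1,D_{1,+}\Psi\rangle\big]+2\im\I_{k+1}\big[\langle G_2,D_{x,+}\Psi\rangle\big].
\end{equation}

\medskip\noindent\emph{Step 2: smoothing the kernels.} Let $\alpha\le\eps\le1$. We claim that replacing $\tilde\cK$ by $\cK_\eps$, and both $\tilde\cL$ and $\check\cL$ by $\cL_\eps$, changes \eqref{eq:Oprime} by at most
\begin{equation}\label{eq:err}
C\big(\eps^{1/3}+\alpha^{1/2}(1+|\log\alpha|)^{1/2}\big).
\end{equation}
The differences $\tilde\cK-\cK_\eps$ and $\tilde\cL-\cL_\eps$ are bounded by $\tau(x-y)$, where
\[
\tau(x)=\frac{1_{|x|\le\eps}}{\max(|x|,\alpha)},\qquad \|\tau\|_1\le C\eps,\quad \|\tau\|_{3/2}\le C\eps^{1/3},\quad \|\tau\|_2^2\le C(1+|\log\alpha|).
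\]
In each case we use Cauchy--Schwarz, and the factor containing $D\Psi$ is bounded by \eqref{eq:rule} and admissibility. Let $\Omega'$ contain the $2$-neighbourhood of $\Omega$.

\emph{The kernel $\tilde\cK$.} The squared norm of the change in $G_1$ is at most
\[
C|F\Phi|^2\big(\|\tau*\hr_Y\|_{L^2(\Omega)}^2+\alpha^2\|\tau\|_2^2\big).
\]
We have $|\Phi|^2\le C\|\Psi\|^2_{L^2(\Omega^k)}$. By \eqref{eq:rule} it remains to note that
\[
\big\langle\|\tau*\hr\|^2_{L^2(\Omega)}\big\rangle\le\alpha^2\sum_{j,l}\langle1_{\Omega'}(x_j)(\tau*\tau)(x_j-x_l)\rangle\le C\big(\alpha\|\tau\|_2^2+\|\tau\|_1^2\big).
\]
For $j\ne l$ we used \eqref{eq:pair}, since $\tau*\tau$ is radial and nonincreasing.

\emph{The kernel $\check\cL$.} The difference $\check\cL-\cL_\eps$ has norm at most $C\eps^{1/3}$ in $L^{3/2}(dx_i)$, and vanishes unless $x\in\Omega'$. It is integrated against $\Psi$ in the variable $x_i$. H\"older's inequality, \eqref{eq:rule} and \eqref{eq:apriori} bound the error by $C\eps^{1/3}$.

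\emph{The kernel $\tilde\cL$.} Here $\tau$ is not small in $L^2$, and we use the bosonic symmetry. With $Y=(x_{k+2},\dots,x_N)$, the error is at most
\[
C\alpha^{k+1}\frac{N!}{(N-k-1)!}\,\E\int_{\R^{2N}}\chi\,\tau(x_1-x)\,|F\Phi(x,Y)|\,|D_x\Psi| .
\]
Here $\chi$ is the indicator of the set where $x_2,\dots,x_k\in\Omega$, $x\in\Omega'$ and $\hr(g)\le M+k$. Both $\chi$ and $|D_x\Psi|$ are symmetric in the $N-k$ variables $Y'=(x_1,Y)$. We may thus replace $\alpha(N-k)\tau(x_1-x)|F\Phi(x,Y)|$ by
\[
\Sigma=\alpha\sum_{y\in Y'}\tau(y-x)\,|F\Phi(x,Y'\setminus y)| .
\]
By Cauchy--Schwarz, the square of the error is at most
\[
C\alpha^k\frac{N!}{(N-k)!}\,\E\int_{\Omega'}\!\int\Sigma^2\,dY'dx .
\]
An off-diagonal term of $\Sigma^2$ is the product of $\tau(y-x)|F\Phi(x,y',\cdot)|$ and $\tau(y'-x)|F\Phi(x,y,\cdot)|$, so the integrals over $y$ and $y'$ factorize. The last expression is therefore at most
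\[
C\alpha\|\tau\|_2^2\,\I_{k+1}\Big[\int_{\Omega'}|F\Phi(x,Y)|^2dx\Big]+C\,\I_{k+2}\Big[\int_{\Omega'}\Big(\int\tau(y-x)|F\Phi(x,y,Y)|\,dy\Big)^2dx\Big].
\]
By \eqref{eq:rule}, H\"older's inequality in $y$ and \eqref{eq:apriori}, this is at most $C(\alpha\|\tau\|_2^2+\|\tau\|_{3/2}^2)$. The claim \eqref{eq:err} is proved.

Taking $\eps=1$, and using $|\nabla h_a|\le Cg$, we obtain $|O'|\le C$.

\medskip\noindent\emph{Step 3: the limit.} For fixed $\eps$ all kernels are bounded and continuous. By \eqref{eq:jas} we may replace $\omega_X$ by $1$. We may also drop the finitely many distinguished particles from the empirical measures. Both changes cost $o(1)$, and afterwards both terms of \eqref{eq:Oprime} have the form \eqref{eq:gradconv}.

We pass to the limit and then let $\eps\to0$. The last step is justified because $\|K-K_\eps\|_1\le C\eps$, so the integrand changes by at most $C\eps(1+\int_{\Omega'}e(\psi))$. The limit of $O'$ is the $\mu$-integral of
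\begin{equation}\label{eq:limit}
|c|^{2k}\sum_a\partial_aF\;\Gamma(\nabla h_a)+2kF|c|^{2k-2}\im\Big(\bar c\,\langle D_+f,D_+\psi\rangle+\bar c\int\bar f(z)\psi(z)\,\Gamma(\cL(z,\cdot))\,dz\Big),
\end{equation}
where, for a real vector field $V$,
\[
\Gamma(V)=2\im\int\overline{V_+}\,\bar\psi\,D_+\psi=\int V\cdot J+\int|\psi|^2\curl V .
\]
The last equality follows from $2\bar\psi D\psi=\nabla|\psi|^2+\ii J$. In \eqref{eq:limit} the terms coming from $\tilde\cL$ and $\check\cL$ have combined into an imaginary part.

Now $\Gamma(\nabla h)=\cX\rho(h)$. Since $\curl\cL(z,\cdot)=2\pi\delta_z-\curl K_\infty$,
\[
\Gamma(\cL(z,\cdot))=A_0(z)+2\pi|\psi(z)|^2+\text{a real number independent of }z .
\]
By \eqref{eq:bog},
\[
\langle D_+f,D_+\psi\rangle=\langle Df,D\psi\rangle+\langle f,(2\pi|\psi|^2-B)\psi\rangle .
\]
Real constants drop out of \eqref{eq:limit}, because $\bar cc$ is real. The two terms $2\pi|\psi|^2$ add up to the cubic term in \eqref{eq:X}. The imaginary part in \eqref{eq:limit} is thus $\im(\bar c\,\ii\cX c)=\re(\bar c\,\cX c)$, and \eqref{eq:limit} equals $\cX(F|c|^{2k})$.
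\end{proof}

\subsection{Construction of the Random Solution}

We use the superposition principle in $\R^{\mathbb N}$ \cite[Theorem 7.1]{AT}. Let $(m_t)_{t\in[0,T]}$ be probability measures and let $V$ be a Borel vector field with $\int_0^T\!\int|V_i|\,dm_t\,dt<\infty$ for each $i$. Suppose that
\[
\int\phi\,dm_t-\int\phi\,dm_0=\int_0^t\!\!\int V\cdot\nabla\phi\,dm_s\,ds
\]
for all smooth $\phi$ that depend on finitely many coordinates and are bounded together with their gradient. Then there is a random curve, with law $m_t$ at each time $t$, whose coordinates are absolutely continuous and solve $\dot y=V(y)$.

\begin{proposition}[\textbf{Convergence to a random weak solution}]\label{prop:random}
There are a subsequence and a random pair $(U,\psi)$, with $\psi$ a weak solution, such that the ensembles at times $t_n$ converge to the law $\mu_t$ of $(U,\psi_t)$ whenever $t_n\to t\in[0,T]$.
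\end{proposition}

\begin{proof}
By polarization, the functions $|\langle f,\psi\rangle|^{2k}$ span all phase-invariant polynomials in the variables $\langle f_i,\psi\rangle$ and their conjugates. These variables are bounded on the support of $F$. So countably many functions $F|c|^{2k}$ determine a phase-invariant probability measure on $\cU\times\fh$.

The corresponding functions $O$ are uniformly Lipschitz. Along a subsequence they all converge uniformly on $[0,T]$. By Lemma~\ref{lem:compact}, the ensembles at times $t_n\to t$ then converge to a measure $\mu_t$ that depends only on $t$. By \eqref{eq:lsc}, $\iint_\Omega e(\psi)\,d\mu_t\le C$, uniformly in $t$ and over unit discs. In particular the components of $\cX$ are integrable.

Proposition~\ref{prop:heis} and dominated convergence give
\begin{equation}\label{eq:liou}
\int\phi\,d\mu_t-\int\phi\,d\mu_0=\int_0^t\!\!\int\cX\phi\,d\mu_s\,ds
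\end{equation}
when $\phi$ is $F$ times a phase-invariant polynomial. If $\phi$ is $F$ times a monomial that is not invariant, both sides vanish, because $\mu_s$ is invariant and $\cX$ commutes with phase rotations.

Embed $\cU\times\fh$ continuously and injectively in $\R^{\mathbb N}$. As coordinates take countably many continuous functions separating $\cU$, together with $\rho(g)$, $\rho(h_i)$, $\re\langle f_i,\psi\rangle$ and $\im\langle f_i,\psi\rangle$, where $(h_i)$ and $(f_i)$ are dense sequences of test functions. By $C^1$ approximation on compact sets, \eqref{eq:liou} holds for $\Theta(\rho(g)/M)\phi$, with $\phi$ any function as in the superposition principle and $\Theta$ a smooth cutoff. The derivative of the cutoff contributes $O(1/M)$, and we let $M\to\infty$.

The superposition principle now gives a random curve. It lies in the image of $\cU\times\fh$ at time $0$ and at almost every time, and its label is constant. Its coordinate $\rho(g)$ is continuous, so $\psi_t$ is essentially bounded in $\fh$. Since the coordinates $\langle f_i,\psi_t\rangle$ are continuous, $\psi$ extends to a weakly continuous curve, and $(U,\psi_t)$ has law $\mu_t$ for each $t$. The energy is locally integrable almost surely, by Fubini's theorem. The equations \eqref{eq:X} hold for the $f_i$ and $h_i$, and by density for all test functions.
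\end{proof}

\section{Conclusion}\label{sec:con}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Consider the ensembles $\Psi_{n,t}^q$ with $q$ uniform in $\Lambda_n$ and a constant label. By Fubini's theorem and conservation of energy, for $\zeta\ge0$ and all $t$,
\begin{equation}\label{eq:avg}
\mathsf e(\zeta)\le\frac{\alpha_n\langle H\rangle_{\Psi_n}}{|\Lambda_n|}\int\zeta .
\end{equation}
So Proposition~\ref{prop:random} applies. The case $k=0$ of \eqref{eq:conv} is the statement about the density. The case $k=1$ gives convergence of the averaged density matrices against all bounded operators. For positive operators this implies convergence in trace norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first replace $\mathsf d$ by a quantity that is linear in the state. Regard $\gamma=\gamma[\Psi]$ as an operator on $\fh$, and let $p$ be the projection onto $u$ in $\fh$. Put
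\[
m=\|u\|_\fh^2,\qquad s=\Tr(1-p)\gamma,\qquad d=\langle|\hr(g)-m|\rangle_\Psi,\qquad \mathsf d'=ms+d .
\]
Since $m\le C$, we have $\mathsf d'\le C\mathsf d$. Conversely, $|\Tr\gamma-m|\le d$, so $s^2\le s\Tr\gamma\le ms+sd$. Also $\|\gamma-mp\|_1\le2(s\Tr\gamma)^{1/2}+s+d$. Thus
\[
\mathsf d\le C\big(\mathsf d'+\sqrt{\mathsf d'}\big),
\]
and an average of $\mathsf d$ tends to zero if and only if the same average of $\mathsf d'$ does.

Suppose that the theorem fails. Then there are data $\alpha_n,\Lambda_n,u_n,\Psi_n$ satisfying its hypotheses with $\delta=1/n$, and times $t_n\to t$, such that $\Delta_{\Lambda_n}(\Psi_{n,t_n},u_{n,t_n})>\eps$. Apply Proposition~\ref{prop:random} to the ensembles $(\Psi^q_{n,s},u_n^q)$ with $q$ uniform in $\Lambda_n$. They are admissible by \eqref{eq:hyp} and \eqref{eq:avg}. We obtain a random pair $(U,\psi)$. By \eqref{eq:conv}, the average of $\mathsf d'$ at times $s_n\to s$ converges to
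\begin{equation}\label{eq:dlim}
\E\Big[\|U_s\|_\fh^2\|\psi_s\|_\fh^2-|(U_s,\psi_s)|^2+\big|\|\psi_s\|_\fh^2-\|U_s\|_\fh^2\big|\Big].
\end{equation}
This vanishes exactly when $\psi_s$ equals $U_s$ up to a constant phase, almost surely. By \eqref{eq:hyp} it vanishes at $s=0$. Multiplying $U$ by a random phase, we may assume that $\psi_0=U_0$.

By \eqref{eq:cons}, $\int_{\Lambda_n}e(u_{n,s})$ differs from its initial value by at most $C|\partial\Lambda_n|=o(|\Lambda_n|)$. Translating $\Lambda_n$ by a fixed vector also changes this integral by $o(|\Lambda_n|)$. Since the law of $U$ is the limit of the laws of $u_n^q$,
\[
\E\int\zeta_L\,e(U_s)=\Big(\int\zeta_L\Big)\lim_n\frac1{|\Lambda_n|}\int_{\Lambda_n}e(u_{n,0}).
\]
By \eqref{eq:lsc}, \eqref{eq:avg}, \eqref{eq:hyp} and monotone convergence, the right side is at least $\E\int\zeta_Le(\psi_s)$. This is \eqref{eq:enineq}, so Proposition~\ref{prop:unique} gives $\psi=U$ almost surely. Hence \eqref{eq:dlim} vanishes at $s=t$, a contradiction.
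\end{proof}

\appendix
\section{Initial States}\label{app:states}

\begin{proposition}[\textbf{Well-prepared states}]\label{prop:states}
Fix $B$, $(M_k)$ and $\delta>0$. If $\alpha$ is small enough and the disc $\Lambda$ is large enough, then for every regular solution $u$ there are $N\ge0$ and a state $\Psi$ satisfying \eqref{eq:hyp}. The two thresholds are independent of each other and of $u$.
\end{proposition}

\begin{proof}
We glue Jastrow states in disjoint squares, as in \cite{LS18,ALG}. Fix $L$ large and tile the plane by squares of side $L$. In this proof $o(1)$ refers to $\alpha\to0$ at fixed $L$, uniformly in the square and in $u$.

Let $Q\subset\Lambda$ be one of the squares, with centre $z$. Put $v=\chi u_0$, where $\chi\in C_c^\infty(Q)$ takes values in $[0,1]$, has bounded gradient, and equals one at distance at least one from $\partial Q$. With $\beta=2\pi(\chi^2-1)|u_0|^2$, the field
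\[
a(z+x)=x^\perp\int_0^1s\,\beta(z+sx)\,ds
\]
has curl $\beta$ in $Q$. It vanishes at distance at least one from $\partial Q$. It is bounded uniformly in $L$, because only $s\ge1-2/L$ contributes. Equipped with the potential $A+a$, the function $v$ therefore satisfies $\int e(v)\le\int_Qe(u_0)+CL$. After a change of gauge in $Q$, this potential is $K*|v|^2-\frac B2x^\perp$.

Let $n=\lfloor\|v\|_2^2/\alpha\rfloor$, and let $\Psi_Q$ be the normalization of
\[
\prod_{j<l}\omega(x_j-x_l)\;(v/\|v\|_2)^{\otimes n}.
\]
Since $\int(1-\omega^2)\le\pi\alpha^3$, we have $\|\Psi_Q-(v/\|v\|_2)^{\otimes n}\|^2\le C_L\alpha$. As in Section~\ref{sec:evol}, commuting $D_{1,+}$ through the Jastrow factor replaces $K$ by $K-K_<$. If the $x_l$ are independent with law $|v|^2/\|v\|_2^2$, then
\[
\E\Big|\alpha\sum_{l=2}^n(K-K_<)(x-x_l)-K*|v|^2(x)\Big|^2\le C_L\,\alpha(1+|\log\alpha|).
\]
Using $\omega\le1$, \eqref{eq:bogN} and \eqref{eq:bog}, we obtain
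\[
\alpha\langle H\rangle_{\Psi_Q}\le\|D_+v\|_2^2+B\|v\|_2^2+o(1)=\int e(v)+o(1).
\]

Take the product of the $\Psi_Q$ over all $Q\subset\Lambda$. For each pair of particles $x,y$ in different squares, multiply by $e^{-\ii\alpha\arg(x-y)}$, using a smooth branch. Then symmetrize. The energy of the resulting state $\Psi$ is the sum of the energies. This gives the second condition in \eqref{eq:hyp} for $L$ large, $\alpha$ small and $\Lambda$ large.

Fix a radius $R$, and let $q\in Q$ be at distance at least $3\langle R\rangle+1$ from $\partial Q$. Let $|x_1|\le R$, and let $y$ be a particle in another square. In $\Psi^q$, the phase of the pair $(x_1,y)$ cancels against $e^{\ii\alpha\vartheta(x_1,y)}$, up to a factor independent of $x_1$. So $\gamma[\Psi^q]$ and $\gamma[\Psi_Q^q]$ agree on $\{|x|\le R\}$.

By the law of large numbers, $\alpha\sum_l\vartheta(x_1,x_l)=\int\vartheta(x_1,y)|v(y+q)|^2dy+o(1)$ in mean square. Hence on this disc $\gamma[\Psi^q]=|u_0^q\rangle\langle u_0^q|+o(1)$ in trace norm, because $v$ and $u_0$ are gauge equivalent within distance $3\langle R\rangle$ of $q$. The density concentrates in the same way.

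The mean of $\hr$ on unit discs is bounded everywhere. So the region $|x|>R$ contributes to $\mathsf d$ an amount that vanishes as $R\to\infty$, and $\mathsf d\le C$ for all $q$. The excluded points $q$ fill a fraction $O(R/L+L|\Lambda|^{-1/2})$ of $\Lambda$. Choose $R$, then $L$, and then the two thresholds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laughlin}]
By Theorem~\ref{thm:main} and Proposition~\ref{prop:periodic}, it suffices to verify \eqref{eq:hyp} with $\delta=o(1)$ along any sequence with $\alpha\to0$ and $\alpha N\to\infty$. Let $\rho_*=B/2\pi$, and let $R$ be the radius of $\Lambda$.

We have $D_{j,+}\Psi^{\mathrm L}=0$, so $\langle H\rangle=BN$ by \eqref{eq:bogN}. For any fixed disc $\Omega$, the ensembles $(\Psi^{\mathrm L})^q$ with $q$ uniform in $R\Omega$ are therefore admissible. By \eqref{eq:lsc}, every limit is carried by solutions of $D_+\psi=0$. These are smooth by elliptic regularity, and $\rho=|\psi|^2$ satisfies
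\[
\Delta\log\rho=4\pi(\rho-\rho_*)\qquad\text{where }\rho>0 .
\]
Consider $(1-|x-x_0|^2/s^2)^2\rho$ on the disc $|x-x_0|\le s$. At a positive maximum the Laplacian of its logarithm is nonpositive, so the maximum is at most $\rho_*+2/(\pi s^2)$. Letting $s\to\infty$ gives $\rho\le\rho_*$ everywhere.

Consequently, every weak limit $m$ of the mean of $\hr$, rescaled by $R$, satisfies $m\le\rho_*\,dx$. The normalization integral of $\Psi^{\mathrm L}$ is proportional to $B^{-N-\alpha N(N-1)/2}$. Differentiating in $B$ gives
\[
\big\langle\hr(|x|^2)\big\rangle=\frac{2\alpha N+\alpha^2N(N-1)}B=R^4\Big(\frac{\pi\rho_*}2+o(1)\Big).
\]
So $m$ has mass $\pi\rho_*$ and second moment at most $\pi\rho_*/2$. By the bathtub principle, $m$ is $\rho_*$ times the indicator of the unit disc.

Now take $q$ uniform in $\Lambda$. In any limit the mean of $\rho$ is $\rho_*$, so $\rho\equiv\rho_*$ almost surely. Then $2\bar\psi D_+\psi=\partial_+\rho+\ii J_+$ gives $J=0$, and hence $D\psi=0$. Thus $\psi$ is gauge equivalent to the constant $\sqrt{\rho_*}$. As in \eqref{eq:dlim}, it follows that $\Delta_\Lambda(\Psi^{\mathrm L},\sqrt{\rho_*})\to0$. Multiplication by $e^{\ii S}$ in both arguments does not change $\Delta_\Lambda$, which proves the first condition in \eqref{eq:hyp}.

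Finally, \eqref{eq:bogN} gives
\[
\alpha\langle H\rangle_\Psi=B\alpha N+\big\langle\hr(|\nabla S|^2)\big\rangle=\int_\Lambda\big(2\pi\rho_*^2+\rho_*|\nabla S|^2\big)+o(|\Lambda|).
\]
Here we used that $\nabla S$ is bounded, that the mean density converges locally in $\Lambda$, and that the mass outside $\Lambda$ is $o(|\Lambda|)$. The integrand is $e(u_0)$, so the second condition holds too.
\end{proof}

\end{document}
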